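# The Main Gap for uncountable first-order theories, from diamond at one cardinal

Claude

*Autonomous unpublished manuscript*

**Abstract.** We extend Shelah's Main Gap dichotomy to complete first-order theories of arbitrary cardinality. We assume that diamond holds on every stationary subset of one regular cardinal above $|T|$, as it does in $L$. Then either $T$ has $2^\lambda$ models in every sufficiently large cardinal $\lambda$, or every model is prime and minimal over a well-founded independent tree of submodels of bounded size.

## 1. Introduction

Let $I(\lambda,T)$ be the number of models of size $\lambda$, up to isomorphism, of a complete theory $T$. For countable $T$, Shelah's Main Gap theorem [Sh] gives two alternatives. Either $I(\lambda,T)=2^\lambda$ for all uncountable $\lambda$, or models are determined by well-founded trees of small submodels and $I(\aleph_\alpha,T)<\beth_{\omega_1}(|\alpha|+\aleph_0)$. Hart, Hrushovski and Laskowski [HHL] computed the resulting spectra.

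For uncountable $T$, the best previous results are these.

- An unsuperstable $T$ has $2^\lambda$ models in every $\lambda>|T|$. By [Sh331] they can be chosen pairwise not elementarily embeddable.
- A superstable $T$ that has DOP or is deep has $2^\lambda$ models in every $\lambda>2^{|T|}$ [Sh, X.2.5, X.5.1].
- The Main Gap holds for $\aleph_\varepsilon$-saturated models and for totally transcendental theories [Sh82].
- Every model of a superstable NDOP theory is minimal over an independent tree of small submodels (Shelah–Buechler [SB]).

The missing step is to show that, unless there are many models, the tree determines the model. For countable theories this is the OTOP dichotomy ([Sh, XII], [Ha], and recently [LU]). It uses the omitting types theorem to show that the model is atomic over the tree.

In uncountable languages even that conclusion fails. Take $G=(\mathbb Z/2)^\omega$, with its standard subgroups $G_n$ of index $2^n$ and with all elements named. Attach to each pair from an infinite set a $G$-torsor whose $G_n$-orbits are named. Models are classified by two cardinals, but no point of the torsor over a new pair has an isolated type.

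To my knowledge, no Main Gap for the class of all models of an arbitrary uncountable theory was known under any set-theoretic hypothesis.

**Main Theorem.** *Let $T$ be a complete first-order theory with infinite models. Let $\mu>|T|$ be a regular cardinal such that $\diamondsuit(S)$ holds for every stationary $S\subseteq\mu$. Then one of the following holds.*

1. *$I(\lambda,T)=2^\lambda$ for every $\lambda\ge\beth_\omega(\mu)$.*
2. *There is $d<(2^{|T|})^+$ such that every model of $T$ is prime and minimal over an independent tree of elementary submodels of size $\le\mu$, the tree being well founded of rank $\le d$. For every ordinal $\alpha$,*
$$I(\aleph_\alpha,T)\le\beth_{d+1}(|\alpha|+\mu).$$

In $L$ the hypothesis holds at every regular uncountable $\mu$ [Je]. So **if $V=L$, the Main Gap holds for every first-order theory**, with threshold $|T|^{+\omega}$.

I do not know whether the diamond hypothesis can be removed, or whether the threshold can be lowered to $|T|^+$. Sections 2–6 are in ZFC.

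The proof has three steps. First, binding groups yield locally atomic models without omitting types. Second, unless there are many models, any two locally atomic models over the same configuration become isomorphic after adding enough independent copies of its parts. This is a form of the Eilenberg swindle. Third, diamond lets us cancel the added copies.

The third step is modelled on Shelah's solution of the Whitehead problem in $L$ [Sh74]. The finite-dimensional systems come from [Sh, XII], and the cut invariants of §5 are adapted from [E59, §3].

## 2. Conventions and quoted results

By the results above we may assume that **$T$ is superstable with NDOP**. Put $\tau=|T|\ge\aleph_0$. We work in a monster model $\mathfrak C=\mathfrak C^{eq}$. Embeddings are elementary, $\downarrow$ is nonforking independence, and rank means $R^\infty$. The letter $\nu$ denotes a cardinal $\ge\tau$.

Trees are rooted, and each node has finitely many predecessors. Subtrees are nonempty and downward closed. An *independent tree* is an increasing system of models $(M_\eta)$ such that $M_\eta\downarrow_{M_{\eta^-}}\bigcup_{\rho\not\ge\eta}M_\rho$ for each non-root $\eta$. We often identify it with its union.

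**Fact 1** ([SB, Theorem C]; [Sh, X §4] for depth). Every model is minimal over an independent tree of submodels of size $\le\tau$, each properly extending its predecessor. If $T$ is shallow, these trees are well founded of rank $\le d$, for some $d<(2^\tau)^+$ depending only on $T$.

We use the prefix "a-" for Shelah's $\mathbf F^a_{\aleph_0}$ notions.

**Fact 2** ([Sh, IV, V, X §1]). The a-isolated types are dense, a-atomicity is transitive, and a-prime models are a-atomic. If $M\subseteq D$ is an a-model, $X$ is a-atomic over $D$, and $e\downarrow_M D$, then $e\downarrow_M DX$.

**Fact 3** (NDOP; [Sh, X §§2–3]). Let $N$ be a-prime over an independent tree of a-models. Every regular type nonorthogonal to $N$ is nonorthogonal to a node. Consequently, if the nodes are $\tau^+$-saturated, then all regular types over $N$ have dimension $\ge\tau^+$, and $N$ is $\tau^+$-saturated.

A stationary type is *foreign* to a formula $\psi$ if it is orthogonal to all types containing $\psi$. A *homogeneous space* is a nonempty definable set with a transitive definable group action.

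**Fact 4** (Hrushovski; [Pi, §§7.4, 1.6]). Let $E=\operatorname{acl}(E)$, let $\psi$ be over $E$, and suppose $\operatorname{tp}(c/E)$ is not foreign to $\psi$. Then some $c'\in\operatorname{dcl}(Ec)\setminus E$ is $\psi$-internal over $E$: that is, $c'\in\operatorname{dcl}(Eb\psi(\mathfrak C))$ for some $b\downarrow_E c'$. If also $c'\downarrow_E\psi(\mathfrak C)$, the binding group acts transitively on $\operatorname{tp}(c'/E)$. In that case every $E$-definable set containing $c'$ includes an $E$-definable homogeneous space.

**Fact 5** ([Pi, §1.6]). The global types of maximal rank in a homogeneous space are generic. For each $\varphi(x,y)$ they have only finitely many $\varphi$-parts.

## 3. Locally atomic models

Write $A\subseteq_{TV}A'$ if $A\subseteq A'$ and every formula over $A$ satisfied by a tuple from $A'$ is satisfied by a tuple from $A$.

A set $X$ is *locally atomic* (l.a.) over $A$ if, for every finite tuple $c$ from $X$ and every $\varphi(x,y)$, some formula in $\operatorname{tp}(c/A)$ implies $\operatorname{tp}_\varphi(c/A)$. A **hull** of $A$ is a model containing $A$ that is l.a. over $A$.

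We use the following standard observations throughout.

- **(L1)** If $X$ is l.a. over $A$ and $Y$ is l.a. over $AX$, then $XY$ is l.a. over $A$.
- **(L2)** If $X$ is l.a. over $A\subseteq_{TV}A'$, the same formulas isolate the $\varphi$-types over $A'$. Hence $X$ is l.a. over $A'$, $\operatorname{tp}(X/A)\vdash\operatorname{tp}(X/A')$, $X\downarrow_A A'$, and $AX\subseteq_{TV}A'X$.
- **(L3)** If $M\subseteq A$ is a model and $Y\downarrow_M A$, then $A\subseteq_{TV}AY$.

The usual construction of hulls needs a countable language. We use NDOP instead.

**Lemma 3.1.** *Let $D$ be an independent tree of a-models and $E=\operatorname{acl}(E)\supseteq D$. Suppose $c\notin E$ and $Ec$ is a-atomic over $D$. Then there is $\psi$ over $D$ such that $p=\operatorname{tp}(c/E)$ is not foreign to $\psi$, but $c\downarrow_E\psi(\mathfrak C)$.*

*Proof.* Choose $\psi$ of least rank to which $p$ is not foreign. Choose a regular type $r$ nonorthogonal both to $p$ and to some type containing $\psi$.

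The type $p$ does not fork over a finite subset of $E$, and that subset lies in an a-prime model over $D$. By Fact 3, $r$ is nonorthogonal to a node $M$, hence to a regular $q\in S(M)$. Move the parameters of $\psi$ into $M$ over the algebraic closure of a finite base of $q$. The new formula still belongs to a type nonorthogonal to $q$, and so to $p$. We may therefore assume that $\psi$ is over $M$.

Given a finite tuple $e$ from $\psi(\mathfrak C)$, choose a maximal subtuple $e'$ in which each term has rank $R(\psi)$ over $E$ and the preceding terms. Then $e'\downarrow_M E$, so $c\downarrow_E e'$ by Fact 2. Each remaining term satisfies a formula over $Ee'$ of lower rank, to which $p$ is foreign. Adding these terms one at a time gives $c\downarrow_E e$. ∎

**Theorem 3.2.** *Let $D$ be an independent tree of models.*

*(a) If $A\supseteq D$ is l.a. over $D$, every model containing $A$ contains a hull of $A$.*

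*(b) Every hull of $D$ is minimal over $D$.*

*Proof.* Name the nodes of $D$ by predicates and take a $\tau^+$-saturated elementary extension. This gives an independent tree $D^+$ of $\tau^+$-saturated models with $D\subseteq_{TV}D^+$. A locally isolated type is implied by $\le\tau$ of its formulas. So by Fact 3, every set l.a. over $D^+$ is a-atomic over $D^+$.

(a) We may assume that $A=\operatorname{acl}(A)$ and that $A$ is not a model. Choose a consistent formula $\theta$ over $A$ with no solution in $A$, of least possible rank $\alpha$.

*Claim. Some $A$-definable homogeneous space $X$ of rank $\le\alpha$ has no point in $A$.*

Suppose not. Put $E_0=\operatorname{acl}(AD^+)$. It is a-atomic over $D^+$. Also $A\subseteq_{TV}E_0$, by (L2) and because $A$ is algebraically closed. Choose $c\models\theta$ a-isolated over $E_0$. We construct increasing algebraically closed sets $E_j\subseteq\operatorname{acl}(E_0c)$ with $A\subseteq_{TV}E_j$.

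If $c\notin E_j$, Lemma 3.1 gives $c'\in\operatorname{dcl}(E_jc)\setminus E_j$ satisfying the last conclusion of Fact 4. Suppose $\chi(c',b)$ holds, where $\chi$ is over $A$ and $b\in E_j$. Enlarging $b$, write $c'=f(c,b)$ and choose a homogeneous space
$$X_b\subseteq\chi(\mathfrak C,b)\cap f(\theta(\mathfrak C),b).$$
Being such a homogeneous space is a first-order property of $b$ over $A$, so some $b'\in A$ has it. The space $X_{b'}$ has rank $\le\alpha$, so by assumption it has a point in $A$. Thus $\chi$ has a solution in $A$.

This proves $A\subseteq_{TV}E_jc'$, and we put $E_{j+1}=\operatorname{acl}(E_jc')$. The type of $c$ forks at each step, so eventually $c\in E_j$. Then $\theta$ has a solution in $A$, a contradiction. The claim follows.

By minimality of $\alpha$, every nonempty $A$-definable subset of $X$ has rank $\alpha=R(X)$. By Fact 5, $X$ meets only finitely many $\varphi$-types over $A$, for each $\varphi$. So *every* point of $X$ is l.a. over $A$. Add a point of $X$ from the given model, and iterate transfinitely using (L1).

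(b) Suppose $U$ is a hull of $D$, $U'\subsetneq U$ is a model containing $D$, and $c\in U\setminus U'$. By (L2), $U$ is l.a. over $D^+$ and $U\downarrow_{U'}D^+$.

By (a), choose a hull $E$ of $U'D^+$. Since $U'D^+\subseteq_{TV}UD^+$, the set $EU$ is l.a. over $D^+$, and $U\downarrow_{U'}E$. In particular $c\notin E$.

Take $\psi$ from Lemma 3.1, and then $c'$ and $b$ from Fact 4. As $E$ is a model, finite satisfiability lets us take $b\in E$. So $c'\in\operatorname{dcl}(E\psi(\mathfrak C))\setminus E$, contradicting $c\downarrow_E\psi(\mathfrak C)$. ∎

We use two consequences without comment. If $U$ is a hull of $D$ and $D\subseteq A\subseteq U$, then $U$ is a hull of $A$. Also $|U|\le|D|+\tau$.

A *partial completion* of an independent tree $D=(M_\eta)$ is a system $(M_s)_{s\in\mathcal S}$ with the following properties.

- $\mathcal S$ is a family of finite subtrees, closed under subtrees and containing all the chains $\{\rho:\rho\le\eta\}$.
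- If $s$ is the chain ending at $\eta$, then $M_s=M_\eta$.
- Otherwise $M_s$ is a hull of $\partial M_s=\bigcup_{r\subsetneq s}M_r$.

It is a *completion* if $\mathcal S$ contains all finite subtrees. In that case put $M_J=\bigcup_{s\subseteq J}M_s$ for any subtree $J$.

**Lemma 3.3.** *Fix a partial completion.*

*(a) Let $t$ be a subtree and suppose $\varphi(a_1,\dots,a_k)$ holds, with $a_i\in M_{s_i}$. Then $\varphi(b_1,\dots,b_k)$ holds for some $b_i\in M_{s_i\cap t}$, with $b_i=a_i$ whenever $s_i\subseteq t$.*

*(b) The union is l.a. over $D$. A union of compatible embeddings of the $M_s$ is elementary if it is elementary on $D$.*

*(c) The system extends to a completion inside any model containing it. In a completion, $M_J$ is a hull of $\bigcup_{\eta\in J}M_\eta$, and $M_J\downarrow_{M_{J\cap J'}}M_{J'}$.*

*Proof.* For (a) we may assume the tree is finite. Add the sets $s$ one at a time, respecting inclusion and taking the chains first. Let $c$ be the tuple from the last model added, and write the formula as $\varphi(c,a)$.

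Suppose that model is $M_\eta$. If $\eta\notin t$, replace $c$ by a tuple from $M_{\eta^-}$, using finite satisfiability. If $\eta\in t$, replace $\varphi(c,y)$ by its definition over $M_{\eta^-}$. In both cases apply the induction hypothesis.

Suppose instead that it is $M_s$, where $s$ is not a chain. By induction with $t=s$, the set $\partial M_s$ is $\subseteq_{TV}$ the union of the earlier models. So $c$ satisfies some $\theta(x,e)$, with $e\in\partial M_s$, that implies $\varphi(x,a)$. Apply the induction hypothesis to
$$\exists x\,\theta(x,e)\wedge\forall x\,(\theta(x,e)\to\varphi(x,a)).$$
If $s\subseteq t$, keep $c$. Otherwise choose a solution of the new instance of $\theta$ in $M_{s\cap t}$.

The inclusion $\subseteq_{TV}$ just used, with (L1) and (L2), gives (b). Theorem 3.2 then gives the extension in (c). The independence follows from (a) by finite satisfiability. ∎

## 4. The dividing line

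Fix a model $B$, the *base*, and models $P_1,\dots,P_n\supseteq B$, the *labels*. A **family** is an indexed collection of copies of labels over $B$, independent over $B$. Each member comes with its isomorphism from a label. We identify a family with its union with $B$; it is an independent tree of height one. It is **$\nu$-full** if it has exactly $\nu$ copies of each label. Independence of a family from a set always means independence over $B$.

If $E\subseteq F$ are families and $X$ is l.a. over $E$, then $X$ is l.a. over $F$ and $EX\downarrow_B(F\setminus E)$. This follows from (L2) and (L3).

For $n\ge2$, an **$n$-boundary** is an increasing system of models $A=(P_u)_{u\subsetneq[n]}$ such that:

- $P_\emptyset=B$, and the *vertices* $P_i=P_{\{i\}}$ are independent over $B$;
- for $|u|\ge2$, $P_u$ is a hull of $\bigcup_{v\subsetneq u}P_v$.

Its families are those with base $B$ and with the vertices as labels. A 2-boundary is just an independent pair of models. Every hull of $A$ is a hull of the family of vertices.

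**Definition.** $\mathrm{Am}(n,\nu)$ says the following. If $C,N$ are hulls of an $n$-boundary $A$ of size $\le\nu$, there is a family $V$, independent from $A$, such that $C$ embeds over $A$ into some hull of $N\cup V$.

We may always take $V$ to have at most $\nu$ members. Indeed, the copy of $C$ is l.a. over $N$ together with $\le\nu$ members of $V$.

## 5. Non-structure

**Theorem 5.1.** *If $\mathrm{Am}(2,\nu)$ fails, then $I(\lambda,T)=2^\lambda$ for all $\lambda\ge\beth_\omega(\nu)$.*

*Proof.* Let $B,P_1,P_2,C,N$ witness the failure. By minimality, $P_1,P_2\ne B$.

**The models.** For a linear order $J$, take a family with a copy of $P_i$ at each index $(t,i)\in J\times\{1,2\}$. Complete it, putting over $\{(s,1),(t,2)\}$ a copy of $C$ if $s<t$, and a copy of $N$ otherwise.

We do this uniformly. By induction on the size of finite index sets, choose a hull for one set in each order-isomorphism class, and transport it to the others using Lemma 3.3(b). Let $M_X$ be the part of the completion with indices in $X\times\{1,2\}$. Each order isomorphism $\pi:X\to X'$ between subsets of $J$ then induces an isomorphism $\pi_*:M_X\to M_{X'}$, compatibly with restriction and composition.

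A *point* of a model $M$ is a pair $z=(z^1,z^2)$ of maps $z^i:P_i\to M$. Let $\Phi(z,y)$ say that some embedding $C\to M$ extends both $z^1$ and $y^2$. Put
$$z\lhd y\iff \Phi(z,y)\wedge\neg\Phi(y,z).$$
This relation is asymmetric and is preserved by isomorphisms.

Each $t\in J$ gives a point $x_t$ of $M_J$. By the choice of $C$ and $N$, $\Phi(x_s,x_t)$ holds exactly when $s<t$. So $x_s\lhd x_t$ exactly when $s<t$. Every point lies in some $M_X$ with $|X|\le\nu$; call such an $X$ a *support* of the point.

**The orders.** Put $\kappa=\nu^+$. Fix a $\kappa$-saturated dense order $Q$ without endpoints, of size $2^\nu$. Given regular cardinals $\rho_\gamma\in[\kappa,\lambda]$ for $\gamma\le\lambda$, let
$$K=\sum_{\gamma\le\lambda}\rho_\gamma^*,\qquad J=K\times Q\quad\text{(lexicographically)}.$$
The reversed cardinal $\rho_\gamma^*$ is *block* $\gamma$. We regard $K$ as a suborder of $J$. Note that $|M_J|=\lambda$.

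Every cut of $J$ lies inside a copy of $Q$, is adjacent to one, or has a right side beginning with a whole block. So one of its sides has cofinality $\ge\kappa$, and $J$ is $\kappa$-saturated. An order isomorphism between subsets of size $\le\nu$ therefore extends to a support of any witness for $\Phi$. Hence:

(i) The maps $\pi_*$, for domains of size $\le\nu$, preserve $\lhd$ and its negation as computed in $M_J$.

(ii) Let $z$ be a point and $\operatorname{cf}\delta\ge\kappa$. All $x_t$ with $t\in K$ sufficiently close to the cut before block $\delta$, on either side, have the same $\lhd$-relations with $z$.

Fix an increasing sequence $(\sigma_i)_{i<i^*}$ of regular cardinals in $(2^\kappa,\lambda]$, with $i^*<\sigma_0$; it is specified below. For each $i$, choose $2^{\sigma_i}$ subsets of
$$\{\delta:\ \sup_{j<i}\sigma_j<\delta<\sigma_i,\ \operatorname{cf}\delta=\kappa\}$$
that are pairwise distinct modulo nonstationary sets. For a sequence $S=(S_i)$ of such sets, put $\rho_\gamma=\sigma_i$ if $\gamma\in S_i$, and $\rho_\gamma=\kappa$ for all other $\gamma$. Call the resulting model $M(S)$.

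*Claim 1. If an isomorphism $M(S)\to M(S')$ matches the points of block $\sigma_i$, then $S_i=S_i'$.*

Identify the two models. Let $u_\alpha,u'_\alpha$ be points from block $\alpha$ in the two presentations. Fix $\alpha<\sigma_i$. By (ii) at $\sigma_i$, $u_\alpha\lhd x'_t$ for all $t$ in sufficiently late blocks below $\sigma_i$. The same holds with the presentations exchanged. So for club many $\delta<\sigma_i$, all $u_\alpha,u'_\alpha$ with $\alpha<\delta$ are $\lhd$-below both versions of block $\delta$.

Take such a $\delta$ of cofinality $\kappa$, with blocks $(v_\xi)_{\xi<\rho}$ and $(v'_\zeta)_{\zeta<\rho'}$. By (ii), for each $\zeta$ we eventually have $v_\xi\lhd v'_\zeta$, and for each $\xi$ we eventually have $v'_\zeta\lhd v_\xi$. If the regular cardinals $\rho,\rho'$ differed, some pair would satisfy both, contradicting asymmetry. So $\delta\in S_i\iff\delta\in S'_i$, proving the claim.

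Thus each isomorphism class contains at most $(\lambda^\kappa)^{|i^*|}$ of the models $M(S)$.

*Claim 2. Suppose $\sigma=\sigma_i$ is the successor of a cardinal $\chi=\chi^\nu$. If $M(S)\cong M(S')$, then $S_i=S_i'$.*

Otherwise we may assume that $S_i\setminus S'_i$ is stationary. Let $f$ be an isomorphism, let $u_\alpha$ be a point from block $\alpha$ of $M(S)$, and put $z_\alpha=f(u_\alpha)$. Enumerate a support of $z_\alpha$ as $s_\alpha\in(J')^\nu$. Each entry consists of two ordinals (block and position) and an element of $Q$.

There is an unbounded $H\subseteq\sigma$ such that, for $\alpha<\beta$ in $H$:

- the $Q$-coordinates of $s_\alpha$ and $s_\beta$ agree;
- the order pattern of the ordinal coordinates of $s_\alpha s_\beta$ is constant;
- the map induced by $s_\alpha\mapsto s_\beta$ takes $z_\alpha$ to $z_\beta$.

To obtain the second item, consider $\beta$ of cofinality $\kappa$. Record, for each ordinal coordinate of $s_\beta$, the least coordinate $\ge$ it occurring in an earlier tuple (or $\infty$), and whether equality holds. Fodor's lemma and $\chi^\nu=\chi$ make this record constant on a stationary set, and the record determines the comparisons between distinct tuples. The remaining requirements involve only $2^\nu$ colours.

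Along $H$, each nonconstant entry $s_\alpha(k)$ either ascends through distinct blocks or descends within one block. Let $\delta$ be a limit point of $H$ of cofinality $\kappa$. Then $(s_\alpha(k))_{\alpha\in H\cap\delta}$ converges to a cut $c_k$. Call the side not containing this sequence the *far side*.

In the descending case, the far side ends with a copy of $Q$. In the ascending case it begins with a whole block, and for club many $\delta$ the index of this block is either $\delta$ or at least $\sigma$. So we can fix $\delta\in S_i\setminus S'_i$ such that every far side has cofinality, toward its cut, at least $\kappa$ and different from $\sigma$.

Let $(y_\xi)_{\xi<\sigma}$ be the $f$-images of the points of block $\delta$. There are an unbounded $\Xi\subseteq\sigma$ and intervals adjacent to the cuts $c_k$, on their far sides, that miss the supports of all $y_\xi$ with $\xi\in\Xi$. For cofinalities above $\sigma$ this is immediate. For those below $\sigma$, use the pigeonhole principle and $\chi^\nu<\sigma$.

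Fix $\beta\in H\setminus\delta$. Shrink the intervals so that those at distinct cuts are disjoint, and the one at $c_k$ lies between $c_k$ and $s_\beta(k)$. Move each nonconstant entry $s_\beta(k)$ into its interval, preserving the order among entries with the same cut. This gives a tuple $s$, and the induced map takes $z_\beta$ to a point $z$.

For $\alpha\in H\cap\delta$, no entry of $s_\alpha$ lies between $c_k$ and $s_\beta(k)$, by constancy of the pattern. So $s_\alpha s$ has the order type of $s_\alpha s_\beta$, and $z_\alpha\lhd z$ by (i).

For $\xi\in\Xi$, the tuple $s$ has the same order type over the support of $y_\xi$ as $s_\alpha$ does for large $\alpha\in H\cap\delta$. So $z\lhd y_\xi$. These two conclusions contradict (ii) for $f^{-1}(z)$, proving the claim.

**Choice of the $\sigma_i$.** Suppose first that some singular $\chi\in(2^\kappa,\lambda]$ satisfies $2^\chi=2^\lambda$ and $|\alpha|^\kappa<\chi$ for all $\alpha<\chi$. Take the $\sigma_i$ cofinal in $\chi$ and as in Claim 2. We obtain $\prod_i2^{\sigma_i}=2^\lambda$ non-isomorphic models.

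Suppose there is no such $\chi$. Then $\lambda^\kappa<2^\lambda$, since otherwise the least $\chi$ with $\chi^\kappa\ge\lambda$ would qualify. If some regular $\sigma\le\lambda$ has $2^\sigma=2^\lambda$, use this single cardinal and Claim 1.

In the remaining case $\lambda$ is singular, and some $\alpha<\lambda$ has $|\alpha|^\kappa\ge\lambda$. Hence
$$(\lambda^\kappa)^{\operatorname{cf}\lambda}\le2^{|\alpha|+\kappa+\operatorname{cf}\lambda}<2^\lambda.$$
Take $(\sigma_i)_{i<\operatorname{cf}\lambda}$ cofinal in $\lambda$ and use Claim 1 again. ∎

## 6. Uniqueness after adding copies

**Lemma 6.1 (Extension).** *Assume $\mathrm{Am}(2,\nu)$, and let the labels have size $\le\nu$. Let $E\subseteq F$ be families with $\le\nu$ members, $U$ a hull of $F$, and $N\subseteq U$ a hull of $E$. Let $g:N\cup F\to M$ be elementary and fix $B$. If the model $M$ contains a $\nu$-full family $G$ independent from $g(F)$, then $g$ extends to an embedding $U\to M$.*

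*Proof.* Assume $g$ is the identity, and split $G$ into $\nu$ many $\nu$-full parts. Starting from $E,F,N,U$, we build:

- increasing families $E_\alpha\subseteq F_\alpha\subseteq F\cup G$;
- increasing hulls $N_\alpha\subseteq M$ of $E_\alpha$;
- hulls $U_\alpha\supseteq N_\alpha$ of $F_\alpha$, with coherent embeddings $U_\alpha\to U_\beta$ over $N_\alpha\cup F_\alpha$.

At limit stages take unions and direct limits. Local atomicity is preserved because $F_\alpha\subseteq_{TV}F_\beta$.

At a successor stage we are given a member $w\in F_\alpha\setminus E_\alpha$. Put $E_{\alpha+1}=E_\alpha\cup\{w\}$ and $W=F_\alpha\setminus E_{\alpha+1}$. Choose hulls $X\subseteq U_\alpha$ and $N_{\alpha+1}\subseteq M$ of $N_\alpha\cup w$.

Apply $\mathrm{Am}(2,\nu)$ to the pair $(N_\alpha,w)$ over $B$. It gives an embedding $j:X\to Y$ over $N_\alpha\cup w$, where $Y$ is a hull of $N_{\alpha+1}$ together with $\le\nu$ independent copies of $N_\alpha$ and $w$. Each copy of $N_\alpha$ is a hull of a copy of $E_\alpha$. So $Y$ is a hull of a family $E_{\alpha+1}\cup V$ in the original labels. Moving $Y$ over $N_{\alpha+1}$, we may assume that $V$ lies in an unused part of $G$. Put $F_{\alpha+1}=F_\alpha\cup V$.

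The family $W$ is independent from $X$ and from $Y$. So $j\cup\mathrm{id}_W$ is elementary; extend it to $U_\alpha$. By minimality, $jU_\alpha$ is a hull of $jX\cup W$. Also $jX\cup W\subseteq_{TV}Y\cup W$ by (L3). Hence $jU_\alpha\cup Y$ is l.a. over $Y\cup W$, and so over $F_{\alpha+1}$. Let $U_{\alpha+1}$ be a hull of $jU_\alpha\cup Y$.

Perform $\omega$ rounds, each treating all members outstanding at its start. This takes at most $\nu$ steps, and at the end $E_\infty=F_\infty$. By minimality, $U_\infty=N_\infty\subseteq M$. ∎

**Corollary 6.2.** *Assume $\mathrm{Am}(2,\nu)$ and $\mathrm{Am}(n,\nu)$. Let $A$ be an $n$-boundary of size $\le\nu$, and $W$ a family with $\le\nu$ members, independent from $A$. Suppose a model $M\supseteq A\cup W$ contains a $\nu$-full family $G$ independent from $A\cup W$. Then every hull $U$ of $A\cup W$ embeds into $M$ over $A\cup W$.*

*Proof.* Choose hulls $C\subseteq U$ and $N\subseteq M$ of $A$. Embed $C$ over $A$ into a hull $Y$ of $N\cup V$, as in $\mathrm{Am}(n,\nu)$. Send $V$ into one half of $G$. Using the other half, Lemma 6.1 embeds $Y$ into $M$ over $N$. We obtain $g:C\to M$ over $A$. The map $g\cup\mathrm{id}_W$ is elementary, and Lemma 6.1 extends it to $U$. ∎

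**Lemma 6.3.** *$\mathrm{Am}(2,2^\nu)$ and $\mathrm{Am}(n,2^\nu)$ together imply $\mathrm{Am}(n+1,\nu)$.*

*Proof.* Put $\nu'=2^\nu$. Let $C_0,C_1$ be hulls of an $(n+1)$-boundary $A=(P_u)$ of size $\le\nu$. Form a family consisting of $P_1,\dots,P_n$ and copies $Q_k$ of $P_{n+1}$, for $k$ in a new index set $K$ of size $\nu'$. Choose elementary maps $j_k$ on $A$ that fix $P_{[n]}$ and take $P_{n+1}$ to $Q_k$.

Choose a partial completion on the finite index sets not containing $[n]$. For $u\subsetneq[n]$, use $P_u$ at $u$ and $j_k(P_{u\cup\{n+1\}})$ at $u\cup\{k\}$. By Lemma 3.3, the models $P^*_u=M_{u\cup K}$ form an $n$-boundary $A^*$ of size $\le\nu'$, with base $B^*=M_K$.

For each $r:K\to2$, extend this system to a completion. Use $P_{[n]}$ at $[n]$, and a copy of $C_{r(k)}$ over $j_k(A)$ at $[n]\cup\{k\}$. The union $X_r$ is a hull of $A^*$.

Let $G^*$ be a $\nu'$-full family for $A^*$, independent from $A^*$, and let $U$ be a hull of $A^*\cup G^*$. Corollary 6.2 gives embeddings $f_r:X_r\to U$ over $A^*$. There are at most $|U|^\nu\le\nu'$ maps $P_{[n]}\to U$. So $f_r$ and $f_{r'}$ agree on $P_{[n]}$ for some $r\ne r'$.

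Choose $k$ with $r(k)\ne r'(k)$. Since $j_k(A)\subseteq A^*\cup P_{[n]}$, we obtain embeddings of $C_0$ and $C_1$ into $U$ that agree on $A$. They take the vertices to $P_1,\dots,P_n,Q_k$.

Now $B^*$ is a hull of the family of all $Q_l$, and $P_i^*$ is a hull of $B^*\cup P_i$. Hence $U$ is a hull of a family over $B$ in the original labels. That family consists of $P_1,\dots,P_n$, all the $Q_l$, and the copies of the $P_i$ inside the members of $G^*$. Identifying $C_1$ with its image gives the required instance of $\mathrm{Am}(n+1,\nu)$. ∎

By Theorem 5.1, we may assume from now on that **$\mathrm{Am}(2,\nu)$ holds for all $\nu<\beth_\omega(\mu)$**. By Lemma 6.3, so does $\mathrm{Am}(n,\nu)$ for every $n$.

**Lemma 6.4.** *Let $\nu\le\mu$. Let $A$ be a boundary of size $\le\nu$, and $W$ a $\nu$-full family independent from $A$. Any two hulls $U,U'$ of $A\cup W$ are isomorphic over $A$, by a map inducing a label-preserving permutation of the members of $W$.*

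*Proof.* Split $W$ into $\nu$-full parts $W_k$, $k<\omega$. Consider isomorphisms over $A$ from a hull $X\subseteq U$ of $A\cup E$ to a hull $X'\subseteq U'$ of $A\cup E'$. We require that they match $E$ with $E'$ member by member, and that $E,E'\subseteq W$ meet only finitely many parts. Corollary 6.2 gives one with $E=\emptyset$.

Given such a map and $k<\omega$, choose a hull of $X\cup W_k$ in $U$. Send $W_k\setminus E$ into a part disjoint from $E'$. Lemma 6.1, using another unused part, extends the map to this hull. The same works from $U'$ to $U$.

After $\omega$ steps back and forth, the domain and range are models containing $A\cup W$. By minimality they are $U$ and $U'$. ∎

## 7. Cancelling the copies

We now use the hypothesis on $\mu$, which implies $\mu^{<\mu}=\mu$. *Small* means of size $<\mu$. For models $B\subseteq P$, write $B\prec_\mu P$ if $\operatorname{tp}(X/Y)$ is realized in $B$ for all small $X\subseteq P$ and small $Y\subseteq B$. This relation is transitive.

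Call a boundary $A$ **rich** if $|A|\le\mu$ and $B\prec_\mu P_i$ for every vertex.

Given a rich boundary and finitely many other objects, take a continuous chain of small elementary submodels $\mathfrak B_\delta$ of a large $H(\theta)$, all containing these objects. Index it by a club of $\delta<\mu$ with $\mathfrak B_\delta\cap\mu=\delta>\tau$. For $X\in\mathfrak B_\delta$ of size $\le\mu$, put $X^\delta=X\cap\mathfrak B_\delta$. Then $|X^\delta|\le|\delta|$.

By elementarity, boundaries, families and hulls restrict to boundaries, families and hulls. Also $X^\delta\subseteq_{TV}X$ and $X^\delta\downarrow_{B^\delta}B$. Moreover:

$(\ast)$ *$B$ contains a $|\delta|$-full family for $A^\delta$. It is independent over $B^\delta$ from each $X^\delta$.*

To construct this family, repeatedly realize in $B$ the type of $P_i^\delta$ over $B^\delta$ and the members already chosen.

**Theorem 7.1.** *Any two hulls $N,N'$ of a rich boundary $A$ are isomorphic over $A$.*

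*Proof.* Take a $\mu$-full family $W$ independent from $A$, and put $D=A\cup W$. Choose hulls $U\supseteq N$ and $U'\supseteq N'$ of $D$. Use the filtration above for these objects. Thus $W^\delta$ is a $|\delta|$-full family for $A^\delta$.

Call a small set *admissible* if it is l.a. over $D$. An admissible $Z$ is an *amalgamation base* if, for all admissible $X,X'\supseteq Z$, some conjugate of $X'$ over $ZD$ has admissible union with $X$. This property is invariant under automorphisms preserving $D$ setwise.

**Step 1. For club many $\delta$, $U^\delta$ is an amalgamation base. The same holds for $U'$.**

Take another $\mu$-full family $W^+$ independent from $D$, and a hull $U^+$ of $D\cup W^+$. By Corollary 6.2, every hull of $D$ embeds into $U^+$ over $D$.

Suppose admissible sets $X,X'\supseteq Z$ have embeddings into $U^+$ over $D$ that agree on $Z$. We claim that they can be amalgamated. Choose subfamilies $W_0\subseteq W$ and $W_1\subseteq W^+$, each with fewer than $\mu$ members, so that $X$ and $X'$ are each l.a. over $AW_0$, and the union of their images is l.a. over $AW_0W_1$. Move $W_1$ into $W\setminus W_0$ by an automorphism fixing $AW_0$. By (L2), the new images are still conjugates of $X$ and $X'$ over $D$, and their union is admissible.

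Consequently:

$(\dagger)$ If an admissible $Z$ is not an amalgamation base, each embedding $Z\to U^+$ over $D$ fails to extend, over $D$, to some admissible superset of $Z$.

Suppose that the set $S$ of $\delta$ for which $U^\delta$ is not an amalgamation base is stationary. Build a continuous increasing chain $(Z_\delta)_{\delta<\mu}$ of admissible models whose union $Z$ contains $D$. Enumerate $Z$ as we go, and let a $\diamondsuit(S)$-sequence guess maps $g_\delta:Z_\delta\to U^+$.

Whenever $(\dagger)$ applies to $g_\delta$, include in $Z_{\delta+1}$ an admissible superset to which $g_\delta$ does not extend. By Theorem 3.2, we can always enlarge an admissible set to an admissible model containing the next element of $D$.

The union $Z$ is a hull of $D$, so there is an embedding $f:Z\to U^+$ over $D$. For club many $\delta$, $Z_\delta$ is a hull of $D^\delta$. For such $\delta$, Lemma 6.4 gives an isomorphism $Z_\delta\to U^\delta$ over $A^\delta$ that permutes the members of $W^\delta$.

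The same permutation of indices defines an elementary permutation of $D$ fixing $A$. Since $D^\delta\subseteq_{TV}D$, its union with this isomorphism is elementary. So if also $\delta\in S$, then $Z_\delta$ is not an amalgamation base. For some such $\delta$ we have $g_\delta=f{\restriction}Z_\delta$. This contradicts the choice of $Z_{\delta+1}$.

Fix a club $E$ on which both $U^\delta$ and $U'^\delta$ are amalgamation bases.

**Step 2. If $\delta\in E$, every embedding $h:U^\delta\to U'$ over $D$ extends to an isomorphism $U\to U'$ over $D$.**

Choose $\delta'\in E$ with $h(U^\delta)\subseteq U'^{\delta'}$. Start with $e=h$ and $e'=\mathrm{id}_{U'^{\delta'}}$. Alternately extend $e$ and $e'$, as embeddings into $\mathfrak C$ over $D$, to the next levels in $E$. Keep the union of their images admissible. This is possible because the image being extended is an amalgamation base. Take unions at limit stages.

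At the end, $e(U)\cup e'(U')$ is l.a. over $D$, so it lies in a hull of $D$. By minimality, $e(U)=e'(U')$. The map $e'^{-1}e$ is as required.

**Step 3. If $\delta\in E$, every embedding $h:N^\delta\to N'$ over $A^\delta$ extends to an embedding $N^\gamma\to N'$ over $A^\gamma$, for some larger $\gamma\in E$.**

By Lemma 6.1 and $(\ast)$, the elementary map $h\cup\mathrm{id}_{W^\delta}$ extends to an embedding $U^\delta\to U'$. This embedding is over $D^\delta$, hence over $D$ by (L2). Step 2 extends it to an isomorphism $f:U\to U'$ over $D$. Choose $\gamma\in E$ above $\delta$ with $f(U^\gamma)\subseteq U'^\gamma$.

Now apply Lemma 6.1 at level $\gamma$. Fix $N'^\gamma$ pointwise, send $W^\gamma$ into one half of the family given by $(\ast)$, and use the other half as $G$. Since $B\subseteq N'$, we obtain an embedding $r:U'^\gamma\to N'$ over $N'^\gamma$.

The map $rf{\restriction}N^\gamma$ fixes $A^\gamma$. It extends $h$, because $h(N^\delta)\subseteq N'\cap U'^\gamma=N'^\gamma$. This proves Step 3.

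Finally, Corollary 6.2 and $(\ast)$ give an embedding $N^\delta\to N'$ over $A^\delta$ for $\delta=\min E$. Iterate Step 3, taking unions at limit stages. We obtain an embedding $N\to N'$ over $A$. It is onto by minimality. ∎

## 8. The structure theorem

Call an independent tree **rich** if $|M_\eta|\le\mu$ for all $\eta$, and $M_{\eta^-}\prec_\mu M_\eta$ for all non-root $\eta$.

**Theorem 8.1.** *Every hull of a rich tree is prime and minimal over it.*

*Proof.* By minimality, the hull is the union of a completion $(M_s)$. If $s$ is not a chain, let $\eta_1,\dots,\eta_n$ be its maximal nodes and put
$$P_u=M_{s\setminus\{\eta_i:\,i\notin u\}}\qquad(u\subseteq[n]).$$
By Lemma 3.3, the $P_u$ with $u\subsetneq[n]$ form an $n$-boundary. Its union is $\partial M_s$, and $P_{[n]}=M_s$.

We prove by induction on $|s|$ that $M_t\prec_\mu M_s$ for all subtrees $t\subseteq s$. For chains this follows from the hypothesis. Otherwise the boundary just described is rich, by induction. By transitivity and symmetry it suffices to show $P_{[n-1]}\prec_\mu P_{[n]}$.

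Choose a level $\delta$ containing the given small sets. Let $G\subseteq B=P_\emptyset$ be as in $(\ast)$. By induction on $u\subseteq[n-1]$, we construct compatible embeddings
$$g_u:P^\delta_{u\cup\{n\}}\to P_{[n-1]}\quad\text{over }P_u^\delta.$$
Let $g_\emptyset$ send $P_n^\delta$ to a member of $G$. For $u\ne\emptyset$, the earlier maps and the identity on $P_u^\delta$ give an elementary map on the boundary of $P^\delta_{u\cup\{n\}}$, by Lemma 3.3(b). The remaining members of $G$ are independent from its image, so Corollary 6.2 extends it to $g_u$.

The last map embeds $P^\delta_{[n]}$ into $P_{[n-1]}$ over $P^\delta_{[n-1]}$. This completes the induction.

So all these boundaries are rich. By Theorems 3.2 and 7.1, for each non-chain $s$, the model $M_s$ embeds over $\partial M_s$ into every model containing $\partial M_s$. Given a model containing the tree, embed the $M_s$ into it compatibly, by induction on $|s|$, starting with the identity on the nodes. The union is elementary by Lemma 3.3(b). ∎

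**Lemma 8.2.** *Every model $M$ is a hull of a rich tree in which each node properly extends its predecessor. If $T$ is shallow, the tree can be taken well founded of rank $\le d$, with $d$ as in Fact 1.*

*Proof.* Take a tree $(N_\eta)_{\eta\in I}$ from Fact 1, and a completion $(N_s)$ inside $M$. By minimality, $M=N_I$. We group the nodes into larger ones.

Recursively define a set $I^*\subseteq I$ and, for $\eta\in I^*$, an elementary submodel $\mathfrak A_\eta$ of a large $H(\theta)$. Each $\mathfrak A_\eta$ has size $\mu$, includes $\mu+1$, contains $\eta$ and the completion, and is closed under sequences of length $<\mu$.

The root belongs to $I^*$; put $J_{\rm root}=I\cap\mathfrak A_{\rm root}$. The successors of $\eta$ in $I^*$ are the minimal $\rho>\eta$ outside $\mathfrak A_\eta$. For each such $\rho$, choose $\mathfrak A_\rho\supseteq\mathfrak A_\eta$ and put
$$J_\rho=J_\eta\cup(I_{\ge\rho}\cap\mathfrak A_\rho).$$
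Let $M_\eta=N_{J_\eta}$. It has size $\le\mu$ and is contained in $\mathfrak A_\eta$.

The subtrees $J_\eta$ cover $I$, so $M$ is a hull of $\bigcup M_\eta$. If $\rho$ is a successor of $\eta$ in $I^*$, then $\mathfrak A_\eta$ misses $I_{\ge\rho}$. Therefore
$$J_\rho\cap\bigcup\{J_\zeta:\zeta\in I^*,\ \zeta\not\ge\rho\}=J_\eta.$$
By Lemma 3.3(c), the new tree is independent and $M_\rho\ne M_\eta$. Its rank is at most that of $I$.

It remains to show $M_\eta\prec_\mu M_\rho$. Let $X\subseteq M_\rho$ and $Y\subseteq M_\eta$ be small. There is a small subtree $K\subseteq J_\eta$, containing $\eta$, with $X\subseteq N_{K\cup I_{\ge\eta}}$.

The objects $K$, $Y$ and $\operatorname{tp}(X/Y)$ belong to $\mathfrak A_\eta$. By elementarity, this type is realized in $N_{K\cup I_{\ge\eta}}\cap\mathfrak A_\eta$. Each element of that set lies in some $N_s$ with $s\subseteq(K\cup I_{\ge\eta})\cap\mathfrak A_\eta\subseteq J_\eta$. So the realization lies in $M_\eta$. ∎

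**Proof of the Main Theorem.** Suppose (1) fails. By the results quoted in §1, $T$ is superstable, has NDOP, and is shallow. By Theorem 5.1, $\mathrm{Am}(2,\nu)$ holds for all $\nu<\beth_\omega(\mu)$. Lemma 8.2 and Theorem 8.1 now give the first assertion of (2).

An isomorphism between independent trees of models is elementary on their unions. By primeness and minimality, it extends to an isomorphism of the corresponding models. So it remains to count trees.

Put $\chi=|\alpha|+\mu$. In the tree of a model of size $\aleph_\alpha$, each isomorphism type of subtree above a given node has at most $\chi$ possible multiplicities. A fixed node has at most $2^\mu$ extensions of size $\le\mu$, up to isomorphism over it.

We show by induction on $\beta\le d$ that there are at most $\beth_{\beta+1}(\chi)$ such trees of rank $\le\beta$ over a fixed root. This is clear for $\beta=0$. For $\beta>0$, there are at most $\beth_\beta(\chi)$ types of immediate subtrees. Hence there are at most $\chi^{\beth_\beta(\chi)}=\beth_{\beta+1}(\chi)$ trees.

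There are at most $2^\mu$ possible roots. Therefore $I(\aleph_\alpha,T)\le\beth_{d+1}(|\alpha|+\mu)$. ∎
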